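# Breaking the $n^{1/3}$ Barrier for Distributed Shortest Paths, Semiring Matrix Multiplication and Triangle Detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two $n\times n$ matrices over any semiring with $n^{O(1)}$ elements can be multiplied in $\tilde O(n^{12/37})=O(n^{0.3244})$ rounds of the Congested Clique. Exact all-pairs shortest paths in weighted directed graphs can be computed deterministically within the same bound. The best bound for both problems had been $\tilde O(n^{1/3})$ since 2015. The exponent $1/3$ in the known bounds for sparse matrices also drops to $12/37$, at every sparsity. In the CONGEST model, we detect and count triangles in $O(n^{0.3303})$ rounds, so detection is polynomially easier than listing. All the results come from one coding scheme, which uses no fast matrix multiplication.

## 1. Introduction

In the CONGEST model, the $n$ vertices of a graph exchange $O(\log n)$-bit messages along its edges in synchronous rounds. In the Congested Clique, every pair of nodes may exchange such a message in each round. Local computation is unrestricted in both models. For matrix problems, node $u$ holds row $u$ of each input and must learn row $u$ of the output.

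### Previous results

**Matrix multiplication.** Censor-Hillel, Kaski, Korhonen, Lenzen, Paz and Suomela [2] multiply matrices over a semiring in $O(n^{1/3})$ rounds of the Congested Clique. This is still the best known bound [5].

Let $nz(S)$ be the number of nonzero entries of $S$. Censor-Hillel, Leitersdorf and Turner [1] compute $ST$ in $O((nz(S)\,nz(T)/n^3)^{1/3}+1)$ rounds. Their central open question is whether sparse multiplication can be made faster. Censor-Hillel, Dory, Korhonen and Leitersdorf [3] added a dependence on the output and obtained

$$O\left(\left(\frac{nz(S)\,nz(T)\,\mathrm{out}(S,T)}{n^5}\right)^{1/3}+1\right)$$

rounds. Here $\mathrm{out}(S,T)\le n^2$ counts the pairs $(u,v)$ such that $S[u,k]$ and $T[k,v]$ are both nonzero for some $k$.

Over fields, dense products take $n^{1-2/\omega+o(1)}$ rounds [2]. By the recent bound $\omega\le 9/4$ [6], this is at most $n^{1/9+o(1)}$. The method needs subtraction.

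**Shortest paths.** Exact all-pairs shortest paths (APSP) with polynomially bounded weights takes $\tilde O(n^{1/3})$ rounds [2]. Faster algorithms were known for small weights and for approximate distances [2, 3, 4]. Alman and Vassilevska Williams [7] recently gave a truly subcubic sequential algorithm. It saves operations rather than communication, and we do not use it.

**Triangles in CONGEST.** Listing all triangles takes $\tilde\Theta(n^{1/3})$ rounds. The upper bound is due to Chang, Pettie, Saranurak and Zhang [8], and the lower bound is from [10, 11]. No polynomially faster algorithm was known for detecting a single triangle; see Open Problem 2.2 in [12]. The best lower bound for detection is $\Omega(\log\log n)$ [13].

### New results

**Theorem 1.** Let $S,T$ be $n\times n$ matrices over a publicly known semiring with $n^{O(1)}$ elements. With high probability, $ST$ can be computed in the Congested Clique in

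$$\tilde O\left(\left(\frac{nz(S)\,nz(T)\,\mathrm{out}(S,T)}{n^5}\right)^{12/37}+1\right)\le \tilde O(n^{12/37})$$

rounds. The algorithm is deterministic if the semiring is a ring, or if its addition is the minimum in a total order. The deterministic bound also holds for integer and min-plus products with polylogarithmically many bits per entry.

**Theorem 2.** Exact APSP in a directed graph with integer weights of absolute value $n^{O(1)}$ and no negative cycle can be computed deterministically in $\tilde O(n^{12/37})$ rounds of the Congested Clique.

**Theorem 3.** In CONGEST, with high probability, the endpoints of every edge can learn the number of triangles containing that edge in $n^{36/109+o(1)}=O(n^{0.3303})$ rounds. In particular, this bound holds for triangle detection.

These results are asymptotic, and the hidden factors are large.

### The idea

The exponent $1/3$ is optimal if every elementary product is evaluated by a machine that holds both factors, and the results are then summed [2, 14]. Our machines instead work on sums of inputs.

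We group the index triples $(i,j,k)$ into classes of size $q$ and send a machine only the sum of the inputs of a class. One vector then serves $q$ triples. From the viewpoint of any one triple, its input has been shifted by an unwanted *mask*.

Any function of $d$ bits is a polynomial of degree at most $d$. Its value can be recovered from $d+1$ differently masked computations, provided each computation knows the masks of the earlier ones. The main step is to build $d+1$ groupings such that the masks of each are cheap to learn for the machines of the later ones. This saves a power of $q$ and costs a factor $O(d^2)$. We take $q$ polynomial in $n$, while $d$ is polylogarithmic.

Two ingredients have known ancestors. Adding entries with cyclically shifted indices comes from Pan's trilinear aggregation [15]. Splitting a low-degree polynomial among players who each miss one summand of its argument is the idea behind protocols of Babai, Gál, Kimmel and Lokam [16].

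### Conventions

The notation $\tilde O$ hides factors polylogarithmic in $n$. A string or integer is *short* if it has polylogarithmically many bits. A *word* has $O(\log n)$ bits.

In a *step of load $L$*, every machine sends and receives at most $L$ words, each addressed to one machine. In the Congested Clique, Lenzen's deterministic routing [17] performs any step of load $n$ in $O(1)$ rounds. A step of load $L$ with a publicly known pattern splits into $L$ matchings, so it takes $O(\lceil L/n\rceil)$ rounds.

## 2. The coded protocol

Fix the following public parameters:

- a power of two $q=2^t$, with $t\ge0$;
- index sets $I,J,K$, where $q^{13}$ divides $|I|$ and $|J|$, and $q^{36}$ divides $|K|$;
- an integer $\lambda\ge\max(|I|,|J|,|K|/q^{24})$;
- a commutative ring $A$ and a degree bound $d\ge1$.

Put
$$P=\frac{|I||J||K|}{q^{25}},\qquad L=q^{24}\lambda .$$

The input consists of *blocks* $x_{ij}\in A^{L/q}$ and $y_{jk},z_{ik}\in A^\lambda$, for $i\in I$, $j\in J$, $k\in K$. For every $x\in A^{L/q}$ there is a publicly known polynomial map $F_x:A^{2\lambda}\to A^{L/q}$ of degree at most $d$. The dependence on $x$ is arbitrary.

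There are $P$ machines. The blocks of each kind are assigned in round-robin order to *home* machines, where they start. There are at most $P$ blocks $x_{ij}$ and at most $q^{12}P$ blocks of each other kind. So each machine is home to at most $3L$ ring elements. In this section we measure load in ring elements.

**Proposition 4.** In $O(1)$ steps of load $O(d^2L)$, with a publicly known communication pattern, the home of every $x_{ij}$ can learn
$$c_{ij}=\sum_{k\in K}F_{x_{ij}}(y_{jk},z_{ik}).$$

For comparison, suppose $|I|=|J|=q^{13}$ and $|K|=q^{36}$. Then $L$ is a $q^{-25}$ fraction of each of the three inputs. The usual three-dimensional algorithm needs a fraction $P^{-2/3}=q^{-25+1/3}$.

### 2.1 Removing masks

**Lemma 5.** Let $F$ be a polynomial map of degree at most $d$ over $A$. For all vectors $w,u_0,\dots,u_d$,
$$F(w)=\sum_{s=0}^{d}\ \sum_{D\subseteq\{0,\dots,s-1\}}(-1)^{|D|}\,F\Big(w+u_s+\sum_{r\in D}u_r\Big).$$

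*Proof.* Let $E_s$ be the shift operator $(E_sF)(w)=F(w+u_s)$, and let $Q_s=\prod_{r<s}(1-E_r)$. Each factor $1-E_r$ lowers the degree and kills constants, so $Q_{d+1}F=0$. Since $Q_s-Q_{s+1}=E_sQ_s$, we get $F=\sum_{s=0}^dE_sQ_sF$. Expanding $Q_s$ gives the formula. ∎

The $s$-th inner sum depends only on $w+u_s$ and on $u_0,\dots,u_{s-1}$.

### 2.2 Classes, lines and cells

Cut $I\times J\times K$ into *boxes* of size $q^{13}\times q^{13}\times q^{36}$. Give each box its own $q^{37}$ machines. This uses exactly $P$ machines. We now describe one box.

Let $\ell=12t$, so that $2^\ell=q^{12}$. Write the indices of the box as
$$i=(a,\alpha),\qquad j=(e,\beta),\qquad k\in\{0,1\}^{[\ell]\times[3]},$$
where $a,e\in[q]$ and $\alpha,\beta\in\{0,1\}^\ell$. We call $a$ the *sheet* of the triple $(i,j,k)$.

A *selector* is a map $\pi:[\ell]\to[3]$. It *selects* the $\ell$ bits $k_{h,\pi(h)}$. The other $2\ell$ bits of $k$ are *free* for $\pi$.

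For $g\in\mathbb Z_3^\ell$, let $R_\pi^g$ act on $(\alpha,\beta,k)$ by applying the rotation
$$(\alpha_h,\ \beta_h,\ k_{h,\pi(h)})\longmapsto(k_{h,\pi(h)},\ \alpha_h,\ \beta_h)$$
exactly $g_h$ times at each position $h$. Then $R_\pi^gR_\pi^{g'}=R_\pi^{g+g'}$. The selected bit at position $h$ moves into $\alpha$ if $g_h=1$, and into $\beta$ if $g_h=2$.

Fix selectors $\pi_0,\dots,\pi_d$ and vectors $g^1,\dots,g^q\in\mathbb Z_3^\ell$, to be chosen in Lemma 6. For a triple $v=((a,\alpha),(e,\beta),k)$, an index $s\in\{0,\dots,d\}$ and a sheet $b$, define
$$v^{s,b}=((b,\alpha'),(e,\beta'),k'),\qquad\text{where }(\alpha',\beta',k')=R_{\pi_s}^{\,g^b-g^a}(\alpha,\beta,k).$$
Then $v^{s,a}=v$ and $(v^{s,b})^{s,b'}=v^{s,b'}$. For each $s$, this gives three partitions of the box.

- An *$s$-class* is a set $\{v^{s,b}:b\in[q]\}$. It has one triple in each sheet.
- An *$s$-line* is obtained by fixing $i$, $j$ and the bits selected by $\pi_s$, and letting the free bits vary. It has $q^{24}$ triples.
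- The map $v\mapsto v^{s,b}$ neither reads nor changes the free bits, so it maps each $s$-line onto an $s$-line. An *$s$-cell* is the union of the $q$ images of an $s$-line.

Thus an $s$-cell consists of $q$ lines, one per sheet. It also consists of $q^{24}$ classes, one per assignment of the free bits. The box has $q^{62}/q^{25}=q^{37}$ cells for each $s$. We give every machine of the box one $s$-cell $C_s$ for each $s$, so that each cell has exactly one owner.

For a triple $v=(i,j,k)$ in sheet $a$, define its input, class sum and mask by
$$w(v)=(y_{jk},z_{ik}),\qquad W_s(v)=\sum_{b\in[q]}w(v^{s,b}),\qquad u_s(v)=\sum_{b\ne a}w(v^{s,b}).$$
So $W_s(v)=w(v)+u_s(v)$, and $W_s$ is constant on $s$-classes.

### 2.3 Masks are cheap in the other groupings

**Lemma 6.** The selectors and vectors can be chosen so that the following holds for every machine. The masks $u_r(v)$, over all $0\le r<s\le d$ and all $v\in C_s$, involve at most $d(d+1)q^{24}$ distinct $y$- and $z$-blocks in total.

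*Proof.* Fix $r<s$ and sheets $a\ne b$. For $c\in\{1,2\}$ let
$$N_c(r,s,a,b)=\big|\{h\in[\ell]:\ \pi_r(h)\ne\pi_s(h)\text{ and }g^b_h-g^a_h=c\}\big|.$$

Let $v$ range over the line of $C_s$ in sheet $a$, and consider a position $h$ counted by $N_1$. The bit $k_{h,\pi_r(h)}$ of $v$ is one of the $2\ell$ bits that vary along this line. In $v^{r,b}$ it has moved into the first index, on which the $y$-block does not depend. Hence the triples $v^{r,b}$ use at most $2^{2\ell-N_1}$ distinct $y$-blocks.

At a position counted by $N_2$, the bit moves into the second index, on which the $z$-block does not depend. So the same triples use at most $2^{2\ell-N_2}$ distinct $z$-blocks.

For every machine, the total number of blocks is therefore at most $q^{24}\Phi$, where
$$\Phi=\sum_{r<s}\ \sum_{a\ne b}\big(2^{-N_1(r,s,a,b)}+2^{-N_2(r,s,a,b)}\big).$$

Choose all selectors and vectors independently and uniformly. Each position is counted by $N_c$ with probability $\frac23\cdot\frac13=\frac29$, independently of the other positions. Since $(8/9)^6=262144/531441<1/2$,
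$$\mathbb E\,2^{-N_c}=(8/9)^{12t}\le4^{-t}=q^{-2}.$$
Thus $\mathbb E\,\Phi\le d(d+1)$, and some choice has $\Phi\le d(d+1)$. ∎

The quantity $\Phi$ does not depend on the input. All machines use the lexicographically first choice with $\Phi\le d(d+1)$, so no randomness is needed.

### 2.4 Proof of Proposition 4

**Evaluation.** Suppose each machine has received the following data.

| Data | Ring elements |
|---|---|
| For each $s$, the $x$-blocks of the $q$ lines of $C_s$ | $(d+1)L$ |
| For each $s$, the sums $W_s$ of the $q^{24}$ classes of $C_s$ | $2(d+1)L$ |
| The blocks counted in Lemma 6 | at most $d(d+1)L$ |

For every $v=(i,j,k)\in C_s$, the machine can then compute
$$G_s(v)=\sum_{D\subseteq\{0,\dots,s-1\}}(-1)^{|D|}F_{x_{ij}}\Big(W_s(v)+\sum_{r\in D}u_r(v)\Big).$$
For each $s$ it outputs the sum of $G_s$ over each of the $q$ lines of $C_s$. These outputs have $(d+1)L$ elements in total.

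By Lemma 5, $\sum_sG_s(v)=F_{x_{ij}}(y_{jk},z_{ik})$. For fixed $s,i,j$, the $s$-lines in all boxes partition $\{i\}\times\{j\}\times K$. Hence $c_{ij}$ is the sum of the $(d+1)|K|/q^{24}$ line sums belonging to $(i,j)$.

**Communication.** It remains to deliver the data and add up the outputs. We divide this work into *tasks*. The size of a task is the number of elements it reads and writes.

Tasks of size at most $L'$ and total size at most $PL'$ can be assigned greedily so that each machine gets total size at most $2L'$. We use three families of tasks, each satisfying these bounds with $L'=O(d^2L)$.

1. *Encoding.* There is one task for each box, each $s$, each assignment of the free bits of $\pi_s$, and each of the $2\lambda$ coordinates of $w$. It reads that coordinate from the $q^{25}$ relevant blocks with those free bits. It writes that coordinate of one class sum to each of the $q^{37}$ machines of the box. Its size is at most $2q^{37}\le2L$, because $\lambda\ge|I|\ge q^{13}$. The total size is $O(dLP)$.

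2. *Copying.* There is one task for each input element. It reads the element from its home and writes it to every encoding task and evaluating machine that needs it. An element of a $y$-block lies in $|I|/q^{13}$ boxes and is needed at most $q^{37}+d+1$ times in each. This is $O(dq^{24}|I|)=O(dL)$ copies. The same holds for $z$-blocks. An element of an $x$-block is needed at most $(d+1)|K|/q^{24}=O(dL)$ times. The total size is the input size plus everything read from these tasks, which is $O(d^2LP)$.

3. *Adding.* There is one task for each coordinate of each $c_{ij}$. It reads the corresponding coordinate of $(d+1)|K|/q^{24}=O(dL)$ line sums and writes their sum to the home of $x_{ij}$. The total size is $O(dLP)$.

Run copying, encoding, evaluation and adding in this order. The tasks and their assignment depend only on the public parameters. ∎

## 3. Triangle sums

A *triangle-sum instance* is a simple tripartite graph with parts $V_1,V_2,V_3$ of size at most $n$ and edge sets
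$$X\subseteq V_1\times V_2,\qquad Y\subseteq V_2\times V_3,\qquad Z\subseteq V_1\times V_3.$$
Each edge is given as a *record*, consisting of its endpoints and a short label. A publicly known function $f$ maps triples of records to short integers. For every $\xi\in X$ we want the sum of $f(\xi,\eta,\zeta)$ over all $\eta\in Y$ and $\zeta\in Z$ that form a triangle with $\xi$. Nothing else is assumed about $f$.

Colorings $\chi_1:V_1\to I$, $\chi_2:V_2\to J$ and $\chi_3:V_3\to K$ divide the records into blocks according to the colors of their endpoints.

**Lemma 7.** Let $q,I,J,K,P$ be as in Section 2, and let $\mu\ge\max(|I|,|J|,|K|/q^{24})$ be an integer. Suppose each block of $X$ has at most $q^{23}\mu$ records, and each block of $Y$ or $Z$ has at most $\mu$. Suppose all records are at the homes of their blocks. Then the homes can learn all triangle sums in $O(1)$ steps of load $\tilde O(q^{24}\mu)$, with a publicly known pattern.

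*Proof.* Take $A=\mathbb Z/2^B\mathbb Z$, where $B$ is polylogarithmic and large enough to recover every triangle sum from its residue. Pad each block to its maximum length with dummy records. Encode each record by the same polylogarithmic number $b$ of bits, and regard each bit as an element of $A$. With $\lambda=b\mu$, the blocks have the lengths required in Section 2.

Set $f$ to zero on triples that contain a dummy or do not form a triangle. For fixed $\xi$, the function $f(\xi,\cdot,\cdot)$ is an integer-valued function of $2b$ bits. It therefore agrees on $\{0,1\}^{2b}$ with a multilinear integer polynomial $f_\xi$ of degree at most $2b$.

For each record $\xi$ of a block $x$, give $F_x$ the output coordinate
$$\sum_{h=1}^{\mu}\sum_{h'=1}^{\mu}f_\xi\big(y^{(h)},z^{(h')}\big),$$
where $y^{(h)}$ denotes the $h$-th group of $b$ coordinates of $y$. Set all other output coordinates to zero. This map has degree at most $d=2b$, and $c_{ij}$ lists the triangle sums of the records in $x_{ij}$. Apply Proposition 4. ∎

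### Balanced colorings

Let $\kappa=C\lceil\log n\rceil$ for a large constant $C$. A coloring with $N$ colors is *good* for a nonnegative weight function $\varphi$ if every color class has weight at most
$$2\Big(\frac{\sum_v\varphi(v)}{N}+\kappa\max_v\varphi(v)\Big).$$

We always take $N=n^{O(1)}$ to be a power of two. Random polynomials of degree less than $\kappa$ over a binary field then give $\kappa$-wise independent uniform colorings with $O(\log^2n)$-bit seeds.

Such a coloring fails to be good for a fixed $\varphi$ with probability at most $N2^{-\kappa}$. To see this, expand the $\kappa$-th moment of the weight of one class as a sum over $\kappa$-tuples of vertices. Each successive vertex is either new or repeats an earlier one. So the moment is at most $(\sum\varphi/N+\kappa\max\varphi)^\kappa$, and Markov's inequality applies.

**Lemma 8.** Consider a bipartite graph on $U\cup U'$ with at most $m$ edges and degrees at most $\Delta$. Let $\chi$ and $\chi'$ color $U$ and $U'$ with $N$ and $N'$ colors, where $N,N'\le m/\Delta$. Suppose that:

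- $\chi$ is good for the degree function, and for the indicator of the neighborhood of every $v\in U'$;
- for every color $i$ of $\chi$, the coloring $\chi'$ is good for the function $\varphi_i$, where $\varphi_i(v)$ is the number of neighbors of $v$ with color $i$.

Then every pair of colors spans $\tilde O(m/(NN')+1)$ edges.

*Proof.* The first assumption gives
$$\sum_v\varphi_i(v)\le2\Big(\frac mN+\kappa\Delta\Big)\le\frac{4\kappa m}N,\qquad \max_v\varphi_i(v)\le2\Big(\frac\Delta N+\kappa\Big)\le2\Big(\frac m{NN'}+\kappa\Big).$$
By the second assumption, each pair of colors spans $O(\kappa m/(NN')+\kappa^2)$ edges. ∎

To apply this lemma to $X$, $Y$ and $Z$ together, choose $\chi_1,\chi_2,\chi_3$ in this order. In our applications each has $O(n)$ colors. Each must then be good for $O(n)$ weight functions, determined by the graph and the earlier colorings. Independent random seeds succeed with high probability.

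### Triangle sums in the Congested Clique

**Theorem 9.** Let $V_1,V_2,V_3$ be copies of the node set, and let each record start at one of its endpoints. All triangle sums can be computed deterministically, and returned to the holders of the $X$-records, in
$$\tilde O\big((|X||Y||Z|/n^5)^{12/37}+1\big)$$
rounds of the Congested Clique.

*Proof.* **Parameters.** By letting each node simulate $O(1)$ nodes, assume that $n$ is a power of $2^{37}$. Assume also that $X,Y,Z$ are nonempty. Round their sizes up to powers of two $m_X,m_Y,m_Z\le n^2$.

Let $q\ge1$ be the least power of two with $m_Xm_Ym_Z\le q^{37}n^5$. Then $q^{37}\le n$. Increase the three numbers, keeping them powers of two and at most $n^2$, until
$$m_Xm_Ym_Z=q^{37}n^5.$$
It suffices to achieve $\tilde O(q^{12})$ rounds. Set
$$|I|=\frac{q^{13}n^2}{m_Y}=\frac{m_Xm_Z}{q^{24}n^3},\qquad |J|=\frac{q^{13}n^2}{m_Z}=\frac{m_Xm_Y}{q^{24}n^3},\qquad |K|=\frac{q^{36}n^2}{m_X}=\frac{m_Ym_Z}{qn^3}.$$

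The first expressions give the divisibility conditions of Section 2 and show that $P=n$. The second expressions show that Lemma 8 applies to each of $X,Y,Z$ with $\Delta=n$. They also show that $|I|$, $|J|$ and $|K|/q^{24}$ are at most $n/q^{24}$. Finally,
$$\frac{m_X}{|I||J|}=q^{23}\cdot\frac n{q^{12}},\qquad\frac{m_Y}{|J||K|}=\frac{m_Z}{|I||K|}=\frac n{q^{12}}.$$
So good colorings satisfy the size hypotheses of Lemma 7 with $\mu=(n/q^{12})\,\mathrm{polylog}\,n$.

**Finding the colorings.** First send each record to both endpoints. When a coloring is to be chosen, each of its $O(n)$ weight functions is either known to one node or has its value at $v$ known to node $v$. In $O(1)$ rounds we can collect every function at a single node, with $O(1)$ functions per node.

Now fix the seed bit by bit. For both values of the next bit, each node counts the pairs consisting of one of its functions and a completion of the seed that is not good for it. The nodes broadcast these short counts and choose the value with the smaller total. The total starts below the number of seeds and at least halves with each bit, so it ends at zero. This takes $\tilde O(1)$ rounds.

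**Running the protocol.** Each node has $O(n)$ records, and each home must receive $\tilde O(q^{12}n)$ records. After an exchange of counts and offsets, the records for each home are divided into batches of $n$. Each batch is routed in $\tilde O(1)$ rounds, for all homes at once. Lemma 7 then takes $\tilde O(q^{24}\mu/n)=\tilde O(q^{12})$ rounds. The answers return along the reverse routes. ∎

## 4. Matrix products and shortest paths

To multiply $S$ and $T$, let $Z$ hold the nonzero entries $S[u,k]$, let $Y$ hold the nonzero entries $T[k,v]$, and let $X$ be a set of wanted positions $(u,v)$.

The *tokens* of a position $(u,v)$ are the pairs $(k,r_k)$, where $S[u,k]$ and $T[k,v]$ are nonzero and $r_k$ is their product. Node $u$ may attach any short label $x$ to the position. One application of Theorem 9 then answers a *query*
$$\sum_{\text{tokens }(k,r_k)}\phi(x,k,r_k)$$
for all wanted positions at once. Here $\phi$ is any public function with short integer values. We need to compute the semiring sum of the tokens from few such queries.

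**Lemma 10.** In any commutative monoid $R$ with $n^{O(1)}$ elements, the sum of at most $n$ tokens can be computed with polylogarithmically many adaptive queries, with high probability.

*Proof.* Choose an integer $\sigma\ge2$ with $|R|<2^\sigma$ and $\sigma=O(\log n)$. A *batch* is a set of $2\sigma^2$ tokens. We first prove two facts.

*(a) Every batch contains a token, with value $b$, such that the sum of the batch equals $\sigma b+r$ for some $r\in R$.*

We use the exchange argument of Eisenbrand and Shmonin [18]. Consider the vectors of nonnegative integer multiplicities on the batch that have total $2\sigma^2$ and give the same sum in $R$ as the batch. Let $c$ be the lexicographically least one.

Suppose its support has at least $2\sigma$ tokens. Since $\binom{2\sigma}{\sigma}>|R|$, two different $\sigma$-subsets $D,D'$ of the support have equal sums. Both vectors $c\pm(\mathbf 1_D-\mathbf 1_{D'})$ are then admissible, and one precedes $c$. This is a contradiction. So the support has fewer than $2\sigma$ tokens, and some multiplicity is at least $\sigma$.

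Choose such a token by a fixed rule and call it the *leader* of the batch.

Say that a list $B=(b_1,\dots,b_{\sigma-1})$ *covers* $r\in R$ if
$$r+\sum_{h\in D}b_h=\sum_{h\in D'}b_h$$
for some $D,D'\subseteq[\sigma-1]$. Fix one such relation for each covered $r$, and put $\psi(r)=\mathbf 1_{D'}-\mathbf 1_D\in\mathbb Z^{\sigma-1}$.

*(b) If two finite multisets of covered elements have the same sum of $\psi$-values, then their sums in $R$ become equal after adding $\sigma(b_1+\dots+b_{\sigma-1})$.*

The Steinitz lemma [19] says that vectors in $\mathbb R^p$ of norm at most 1 and sum zero can be ordered so that every partial sum has norm at most $p$. It holds for every norm. Apply it in the maximum norm to the vectors $\psi(r)$ from the first multiset and $-\psi(r)$ from the second.

Start with the first multiset together with $\sigma$ copies of each $b_h$, and process the vectors in this order. For a member of the first multiset, apply its relation from left to right, removing that member. For a member of the second, apply its relation from right to left, creating that member.

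The number of copies of $b_h$ is always $\sigma$ plus the $h$-th coordinate of the partial sum, so it is at least 1. Every replacement is therefore possible, and none changes the sum in $R$. At the end we have the second multiset and $\sigma$ copies of each $b_h$. This proves (b).

*The algorithm.* We remove tokens in phases. The set of remaining tokens will always have a short description. We can then count them with one query. We can also read a uniformly random one, by choosing a random rank and doing a binary search on $k$.

If at most $2\sigma^3$ tokens remain, read them all. Otherwise draw $\sigma-1$ disjoint random batches and let $B$ list their leaders. Query the sum of $\psi$ over the other remaining tokens covered by $B$.

By (a), the sum of the batches has $\sigma(b_1+\dots+b_{\sigma-1})$ as a summand. By (b), the answer to the query therefore determines the joint sum of the batches and the covered tokens. To compute it, replace the covered tokens by any multiset of covered elements with the same $\psi$-sum. Record this joint sum and remove all these tokens. The removed set is described by the batches, so the description grows by a short string.

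*Progress.* Imagine drawing one more disjoint random batch. Two different subsets of the $\sigma$ leaders have equal sums, so some leader is covered by the others. By symmetry, the last leader is covered by $B$ with probability at least $1/\sigma$.

The last batch is uniform among the tokens outside the earlier batches. Hence $B$ covers, in expectation, at least a $1/(2\sigma^3)$ fraction of those tokens. After $O(\sigma^3\log n)$ phases, no token remains with high probability. ∎

**Proof of Theorem 1.** We first find the $\mathrm{out}(S,T)$ positions that have a token. Pad $n$ to a power of two. At level $p=0,\dots,\log n$, divide the columns of $T$ into $2^p$ equal intervals. Replace each interval by the entrywise OR of its nonzero pattern. This is a local operation and does not increase $nz(T)$.

At level 0, count the tokens of all $n$ positions. By Theorem 9 this takes $\tilde O(1)$ rounds. At each later level, count tokens only for the two children of each position that had a token. There are at most $2\,\mathrm{out}(S,T)$ such children, so each level meets the claimed bound. The last level gives the required set $X$.

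Now apply Lemma 10 to the additive monoid of the semiring, for all positions of $X$ in parallel. Each query costs one application of Theorem 9.

The deterministic cases do not need Lemma 10. An integer sum is one query. The additive group of a finite ring is a product of $O(\log n)$ cyclic groups, and one query per factor suffices. A minimum is found by binary search, counting the tokens below a threshold. ∎

**Proof of Theorem 2.** Put zeros on the diagonal of the weight matrix and square it $\lceil\log n\rceil$ times under the min-plus product. All finite entries have $O(\log n)$ bits, so Theorem 1 applies. ∎

## 5. Triangle counting in CONGEST

We follow the expander framework of [8] and use two results of Chang and Saranurak [9, Theorems 1.1 and 1.2].

- **Decomposition.** In $n^{o(1)}$ rounds, the edge set $E$ can be partitioned into a remainder $E^{\mathrm r}$ of size at most $|E|/6$ and the edge sets of vertex-disjoint *clusters*, each of conductance at least $n^{-o(1)}$.
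- **Routing.** In a graph of conductance at least $n^{-o(1)}$, suppose each vertex $v$ is the source and destination of at most $\Lambda\deg(v)$ messages, where $\Lambda\ge1$. Then all messages can be delivered in $\Lambda n^{o(1)}$ rounds.

We call such a routing operation $\Lambda$ *super-rounds*.

**Lemma 11.** Let $H$ have at most $n$ vertices and conductance at least $n^{-o(1)}$, and let some of its edges be marked. With high probability, in $n^{36/109+o(1)}$ rounds on $H$, every edge learns how many triangles contain both it and at least one marked edge.

*Proof.* Let $q$ be the least power of two with $q^{109}\ge n$, and put $\tau=q^{36}=O(n^{36/109})$. It suffices to use $\tilde O(\tau)$ super-rounds.

The diameter of $H$ is $n^{o(1)}$, so counts and random seeds can be shared over a BFS tree. Below, $\deg$ always means the degree in $H$. Vertices removed from the counting problem still take part in communication. We use three tools.

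*Removing a set $D$ of vertices.* If every vertex of $D$ has degree below $\tau$, each sends its neighbor list to all its neighbors. If instead $|D|\le2\tau$, every vertex sends its list of neighbors in $D$ to all its neighbors. Marks are included in the lists.

In either case, after $O(\tau)$ rounds every triangle containing $v\in D$ is known to its other two vertices. So each edge has an endpoint that knows all triangles through that edge that meet $D$. We count these triangles and remove $D$.

*Simulating machines.* Suppose the vertices of degree at least $c$ have total degree at least $2cP$. Let each of them host $2^{\lfloor\log(\deg(v)/c)\rfloor}$ machines. This provides at least $P$ machines, and a step of load $L$ takes $\lceil L/c\rceil$ super-rounds.

For addressing, renumber the vertices in order of the number of machines they host, as in [8]. There are only $O(\log n)$ different such numbers. So the renumbering, and a broadcast of how often each number occurs, take $n^{o(1)}$ rounds on the BFS tree. Every vertex can then compute the host of every machine.

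*Solving the remaining instance.* Take three copies of the remaining vertex set, and let $X$, $Y$ and $Z$ each consist of the remaining edges in both directions. Let $f$ indicate the presence of a marked edge. Suppose each of the three sets has at most $M$ records. Let $\rho$ and $p$ be powers of two, possibly 1. We claim:

> $(*)$ If $M\ge\rho^3p^{62}$ and all remaining vertices have degree at most $M/(\rho p^{36})$, then $\rho^3p^{37}$ machines solve the instance with load $\tilde O(M/(\rho^2p^{25}))$.

To see this, choose random colorings with $|I|=|J|=\rho p^{13}$ and $|K|=\rho p^{36}$. By Lemma 8, with high probability Lemma 7 applies with $p$ in place of $q$ and
$$\mu=\Big\lceil\frac{M}{\rho^2p^{49}}\Big\rceil\,\mathrm{polylog}\,n\ \ge\ \rho p^{13}.$$
Moving the records to their homes and the answers back stays within the same load at the machines. It adds only $\tilde O(\deg(v))$ words at each vertex $v$.

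*The algorithm.* First remove the vertices of degree below $\tau$. If none remain, we are done. Otherwise let $M$ be the total degree of the remaining vertices, and apply the first of the following cases that holds.

1. **Some vertex has degree at least $M/\tau$.** It collects the whole instance and returns the answers in $\tilde O(\tau)$ super-rounds.

   In the other cases all degrees are below $M/\tau$. So the degree condition in $(*)$ holds whenever $p=1$ and $\rho\le\tau$. Also $M>\tau^2$.

2. **$M\le\tau^4$.** Let $\rho$ be the largest power of two with $\rho^3\le M/(2\tau)$. Then $\rho\le\tau$. Simulate $\rho^3$ machines with $c=\tau$ and apply $(*)$ with $p=1$. The number of super-rounds is $\tilde O(M/(\rho^2\tau))=\tilde O(\rho)\le\tilde O(\tau)$.

   In the other cases $M>q^{144}$. Call a vertex *heavy* if its degree is at least $M/q^{60}$.

3. **There are more than $2\tau$ heavy vertices.** Simulate $\tau$ machines with $c=M/q^{60}$. Apply $(*)$ with $p=1$ and $\rho=q^{12}$. The load is $\tilde O(M/q^{24})$, which takes $\tilde O(q^{36})$ super-rounds.

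4. **There are at most $2\tau$ heavy vertices.** Remove them. Now $(*)$ applies with $p=q$ and $\rho=q^{24}$, since $M\ge q^{134}$ and the remaining degrees are at most $M/q^{60}$. It uses $P=q^{109}$ machines with load $\tilde O(M/q^{73})$.

   Take $c=M/(4P)$. Since $n\le P$, the vertices of degree below $c$ have total degree at most $M/4$. The others have total degree at least $3M/4\ge2cP$, so the machines can be simulated. The number of super-rounds is $\tilde O(q^{109-73})=\tilde O(\tau)$. ∎

**Proof of Theorem 3.** Compute a decomposition, with clusters of conductance at least $\phi=n^{-o(1)}$. Call a vertex of a cluster $C$ *interior* if it has at least as many edges in $C$ as in $E^{\mathrm r}$. Mark the cluster edges with two interior endpoints.

The number of cluster edges with a non-interior endpoint is at most $2|E^{\mathrm r}|$. So at most $3|E^{\mathrm r}|\le|E|/2$ edges are unmarked.

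Let $H_C$ consist of $C$ and all edges of $E^{\mathrm r}$ incident to an interior vertex of $C$. Every triangle with a marked edge in $C$ lies in $H_C$. No triangle has marked edges in two clusters, because the clusters are vertex-disjoint. Every edge lies in at most two of the graphs $H_C$.

We check that $H_C$ has conductance at least $\phi/4$. Consider a cut of $H_C$ with $e$ edges, and let $U$ be the side with the smaller volume in $C$. Then $\mathrm{vol}_C(U)\le e/\phi$. Each added edge with both endpoints in $U$ is incident to an interior vertex in $U$, so there are at most $\mathrm{vol}_C(U)$ such edges. Therefore
$$\mathrm{vol}_{H_C}(U)\le3\,\mathrm{vol}_C(U)+e\le4e/\phi .$$

Run Lemma 11 on all the graphs $H_C$ in parallel, at the cost of a factor 2 in congestion. For each edge, this counts every triangle through it that has a marked edge, exactly once. Delete the marked edges and repeat. After $O(\log n)$ iterations no edge remains, and every triangle has been counted in exactly one iteration. ∎

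## 6. Concluding remark

We do not claim that $12/37$ or $36/109$ is optimal. The results show that $n^{1/3}$, which is tight for listing triangles, is not tight for summing an arbitrary function of short labels over them. Whether such sums can be computed in $n^{o(1)}$ rounds of the Congested Clique remains open.
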